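\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linkcolor=blue,citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{problem}{Problem}

\newcommand{\tr}[1]{\textnormal{tr}(#1)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\claim}[1]{\medskip\noindent\textsf{Claim #1 :}}
\newenvironment{claimproof}{\begin{proof}[\textnormal{\texttt{Proof of the Claim}}]\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\title[Blocks in a $3$-chromatic intersecting family of $k$-sets]{On the minimum number of blocks\\ in a $3$-chromatic intersecting family of finite sets}
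\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1975 Erd\H{o}s and Lov\'asz asked for the least number $\mu(k)$ of blocks in a $3$-chromatic intersecting family of $k$-sets. These are the maximal intersecting families whose only minimal blocking sets are their own blocks. A random colouring shows that $\mu(k)\geq 2^{k-1}$. By iterating the Fano plane, Erd\H{o}s and Lov\'asz showed that $\mu(k)\leq 7^{(k-1)/2}$ when $k$ is a power of $3$, and the growth rate of $\mu(k)$ has remained undecided between $2$ and $\sqrt7$. In this paper we determine it. We prove that $\mu(k)\leq 2^{k+k^{0.99}}$ for every sufficiently large $k$. Hence $\mu(k)^{1/k}$ tends to $2$, just as it does when the family is not required to be intersecting.
\end{abstract}
\maketitle

\section{Introduction}

We use the terminology of Majumder \cite{Maj}. All our \emph{families} are finite collections of finite sets. The sets are the \emph{blocks} of the family and their elements are its \emph{points}. A family is \emph{$k$-uniform} if each block has $k$ points, and \emph{intersecting} if no two blocks are disjoint. A set meeting all blocks of $\cF$ is a \emph{blocking set} of $\cF$. The least size of a blocking set is written $\tr{\cF}$. The blocking sets of exactly this size are the \emph{transversals} of $\cF$, and they form the family $\cF^{\top}$. A $k$-uniform family with $\cF=\cF^{\top}$ is a \emph{maximal intersecting family}, or $MIF(k)$.

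A family is \emph{$2$-colourable} if its points can be coloured red and blue so that every block receives both colours. The red points of such a colouring form a blocking set containing no block, and conversely. Thus
\begin{equation}\label{eq:colour}
\cF \text{ is not $2$-colourable}\iff\text{every blocking set of $\cF$ contains a block of }\cF.
\end{equation}

\begin{definition}
For $k\geq2$, a \emph{$3$-chromatic $k$-clique} is a $k$-uniform intersecting family which is not $2$-colourable. (Three colours always suffice for such a family.) We write $\mu(k)$ for the least number of blocks in a $3$-chromatic $k$-clique.
\end{definition}

By \eqref{eq:colour}, the $3$-chromatic $k$-cliques are precisely those $MIF(k)$'s in which every inclusion-minimal blocking set is a block. Erd\H{o}s and Lov\'asz \cite{EL} raised three questions about their size: how many points can they have, how many blocks can they have, and how few blocks can they have?

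For $MIF(k)$'s the first two questions are by now well understood. After work of Tuza \cite{Tuza} and Majumder \cite{Maj}, the maximum number of points was shown to be $(\frac12+o(1))\binom{2k-2}{k-1}$ by Iarovikova, Kupavskii, Liu, Lobatskii and Shubin \cite{IKLLS}. The maximum number of blocks is $k^k\exp(-k^{1/2+o(1)})$, by Zakharov \cite{Zak} and Frankl, Wang, Yang and Zhang \cite{FWYZ}.

This paper is about the third question. Let $m(k)$ be the least number of blocks in a $k$-uniform family, intersecting or not, which is not $2$-colourable. Erd\H{o}s \cite{E63,E64} proved that
\begin{equation}\label{eq:propB}
2^{k-1}\leq m(k)=O(k^22^k),
\end{equation}
and Radhakrishnan and Srinivasan \cite{RS} improved the lower bound by a factor of order $\sqrt{k/\log k}$. Of course $\mu(k)\geq m(k)$. However, the upper bound in \eqref{eq:propB} comes from a random family, which is far from intersecting. For cliques, Erd\H{o}s and Lov\'asz substituted the Fano plane repeatedly into itself and obtained
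\begin{equation}\label{eq:fano}
\mu(k)\leq 7^{(k-1)/2}\quad\text{when $k$ is a power of $3$}.
\end{equation}
They left open whether $\mu(k)^{1/k}$ stays away from $2$. To our knowledge, neither the base $2$ nor the base $\sqrt7=2.645\ldots$ has been improved since; see, for instance, the list of open questions in Cherkashin \cite[Section~3]{Che}.

Our main result (Theorem~\ref{thm:main}) is that, for all $k$,
\begin{equation}\label{eq:main}
\mu(k)\leq 2^{\,k+O(k^{63/64}\log k)}.
\end{equation}
Together with \eqref{eq:propB}, this gives
\begin{equation}\label{eq:limit}
\lim_{k\to\infty}\mu(k)^{1/k}=2.
\end{equation}
In the language of Boolean functions, there is a self-dual monotone function with only $2^{k+o(k)}$ prime implicants, all of length $k$. To describe the proof we need one more notion.

\begin{definition}
A family is \emph{unmixed} if all its minimal blocking sets have the same size. Equivalently, every blocking set contains a transversal.
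\end{definition}

Theorem~\ref{thm:step} reduces the problem to finding $b$-uniform unmixed families $\cG$, not $2$-colourable, such that $\cG$ has about $2^b$ blocks and $\cG^\top$ has about $2^{\tr{\cG}}$ blocks. Informally, both the blocks and the transversals must cost one bit per point to specify. The random family of Erd\H{o}s, made unmixed in Theorem~\ref{thm:gadget}, has cheap blocks but expensive transversals.

We take many disjoint copies of this family. Each new block consists of transversals in a few copies (its \emph{head}) and of blocks in many more copies (its \emph{tail}). Such a block is cheap on average. The difficulty is to choose the heads and tails so that the minimal blocking sets of the new family also use transversals in only a small proportion of the copies. This is done in Theorem~\ref{thm:skeleton}, which is the heart of the paper. The resulting family is nearly unmixed (Theorem~\ref{thm:near}), and Theorem~\ref{thm:exact} makes it exactly so at a small cost.

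Besides the random family of \cite{E64}, we borrow the following ideas. Attaching a private block at every point to obtain an unmixed family is the familiar device of whiskering (see Villarreal \cite{Vil} for graphs). Construction~\ref{con:step} extends a recursion of Erd\H{o}s and Lov\'asz \cite{EL}, which is its case $b=1$. Theorem~\ref{thm:skeleton} uses the tournaments found by Erd\H{o}s \cite{ESch} in answer to a question of Sch\"utte, in which any few vertices are all beaten by a single vertex. We were led to them by the use of related digraphs in \cite{AHLNVW}.

We have not tried to optimize the exponent $63/64$, and we do not improve the lower bound $\mu(k)\geq m(k)$. So the following finer question remains.

\begin{problem}
Is $\mu(k)/2^k$ bounded by a polynomial in $k$?
\end{problem}

\section{Proofs}

We write $\#(X)$ for the size of $X$. Logarithms are natural, and all constants implied by the $O$-notation are absolute. The only outside estimate we need is the Chernoff bound for a hypergeometric random variable $\xi$ (see \cite[Theorems~2.1 and~2.10]{JLR}):
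\begin{equation}\label{eq:chernoff}
\text{if }\ \mathbb{E}\,\xi\geq\lambda>0,\ \text{ then }\ \mathbb{P}(\xi\leq\lambda/2)\leq e^{-\lambda/8}.
\end{equation}

\begin{theorem}\label{thm:gadget}
For every $s\geq2$ there is an unmixed $s$-uniform family $\cE(s)$ with $2s^3$ points which is not $2$-colourable and satisfies
\[
\tr{\cE(s)}=2s^2,\qquad \#(\cE(s))\leq 5s^22^s,\qquad \#(\cE(s)^\top)\leq s^{2s^2}.
\]
\end{theorem}
\begin{proof}
We start with the argument of \cite{E64}. Let $S$ be a set of $2s^2$ points. In any $2$-colouring of $S$, some colour occurs at least $s^2$ times. So a random $s$-subset of $S$ is monochromatic with probability at least
\[
\prod_{i=0}^{s-1}\frac{s^2-i}{2s^2-i}\geq 2^{-s}\prod_{i=0}^{s-1}\Bigl(1-\frac{i}{s^2}\Bigr)\geq 2^{-s-1}.
\]
Choose $4s^22^s$ such subsets independently. The probability that some colouring makes none of them monochromatic is at most $2^{2s^2}e^{-2s^2}<1$. Fix a choice which is not $2$-colourable. For each $x\in S$, add a block $B_x$ consisting of $x$ and $s-1$ new points which lie in no other block. Call the resulting family $\cE(s)$. It has at most $5s^22^s$ blocks and is not $2$-colourable.

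The $2s^2$ blocks $B_x$ partition the point set. If a blocking set has two points in some $B_x$, then one of them is a new point and may be deleted. So a minimal blocking set consists of exactly one point from each $B_x$. The remaining assertions follow.
\end{proof}

\begin{construction}\label{con:step}
Let $\cG$ be an unmixed $b$-uniform family which is not $2$-colourable, with $\tr{\cG}=t\geq b+2$. Let $\cC$ be a $3$-chromatic $(t-b)$-clique having no point in common with $\cG$. Put
\[
\cG*\cC:=\cG^\top\sqcup\{B\sqcup C: B\in\cG,\ C\in\cC\}.
\]
\end{construction}

\begin{theorem}\label{thm:step}
The family $\cG*\cC$ is a $3$-chromatic $t$-clique. Consequently
\[
\mu(t)\leq\#(\cG^\top)+\#(\cG)\,\mu(t-b).
\]
\end{theorem}
\begin{proof}
The family is $t$-uniform. By \eqref{eq:colour}, each transversal of $\cG$ contains a block of $\cG$, so it meets every other transversal. It also meets every set $B\sqcup C$. Two sets of the latter form meet because $\cC$ is intersecting. Thus $\cG*\cC$ is intersecting.

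Colour its points red and blue. Some $C\in\cC$ is monochromatic, say red. If some $B\in\cG$ is red, then $B\sqcup C$ is a red block. Otherwise the blue points form a blocking set of $\cG$. As $\cG$ is unmixed, they contain a member of $\cG^\top$.
\end{proof}

We now construct the system of heads and tails.

\begin{theorem}\label{thm:skeleton}
Let $q$ be a sufficiently large integer, and put
\[
n=256q^{14},\qquad h=8q^6,\qquad w=q^7.
\]
Let $V$ be an $n$-set. There is a finite set $J$ of \emph{types} and, for each $z\in J$, a family of $h$-subsets of $V$ (the \emph{heads} of type $z$) and a family of $w$-subsets of $V$ (the \emph{tails} of type $z$), with the following properties.
\begin{enumerate}[\upshape(a)]
\item A head and a tail of the same type are disjoint.
\item Let $Z\subseteq U\subseteq V$, and suppose that no type has both a head contained in $Z$ and a tail contained in $U$. Then $\#(Z)<n/q$. Moreover, there is a set $W\subseteq V\smallsetminus U$ with $\#(W)\leq 2n/q$ which meets every tail of every type that has a head contained in $Z$.
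\end{enumerate}
\end{theorem}
\begin{proof}
Put $d=q^3$. As in \cite{ESch}, consider a random tournament on $4^d$ vertices. The probability that, for some $d$ vertices, no vertex beats them all is at most
\[
4^{d^2}(1-2^{-d})^{4^d-d}<1.
\]
Fix a tournament in which this does not happen. Replace each vertex by $2n$ copies, orienting the edges between copies of the same vertex arbitrarily. Let $J$ be the vertex set of the new tournament. Then $\#(J)=e^{O(q^3)}$, and
\begin{equation}\label{eq:beat}
\text{for any set of at most $q^3$ types, at least $2n$ other types beat all of them.}
\end{equation}

To each type $z$ we shall attach a partition $\pi_z$ of $V$ into $q^2$ \emph{cells} of equal size. Given $Y\subseteq V$ with $\#(Y)=n/q$, call the type $z$ \emph{skew} for $Y$ if some cell of $\pi_z$ contains fewer than $n/(2q^3)$ elements of $Y$.

\claim{1} The partitions can be chosen so that every $(n/q)$-subset of $V$ has fewer than $q^3$ skew types.

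\begin{claimproof}
Choose them independently and uniformly at random. For a fixed $Y$, the number of elements of $Y$ in a given cell is hypergeometric with mean $n/q^3$. By \eqref{eq:chernoff}, each type is skew with probability at most $q^2e^{-n/(8q^3)}$, independently of the other types. So the claim fails with probability at most
\[
\binom{n}{n/q}\Bigl(\#(J)\,q^2e^{-n/(8q^3)}\Bigr)^{q^3}
\leq\exp\Bigl(\frac nq\log(eq)+O(q^6)-\frac n8\Bigr),
\]
which is less than $1$ for large $q$.
\end{claimproof}

Fix such partitions. To each type $z$ we shall also attach a set $D_z\subseteq V$ of size $\sqrt n=16q^7$. The heads and tails are then defined as follows.
\begin{itemize}
\item A head of type $z$ is an $h$-subset of $D_z$ which has at least $2q^4$ elements in each cell of $\pi_y$, for every type $y$ that beats $z$.
\item A tail of type $z$ is a subset of $V\smallsetminus D_z$ which has exactly $q^5$ elements in each cell of $\pi_z$.
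\end{itemize}
A tail has $q^7=w$ elements, and (a) holds.

\claim{2} The sets $D_z$ can be chosen so that
\begin{enumerate}[(i)]
\item $\#(D_y\cap D_z)<q^3$ whenever $y\neq z$, and
\item every $(n/q)$-subset of $V$ contains a head and a tail of the same type.
\end{enumerate}

\begin{claimproof}
Choose them independently and uniformly at random. Two given sets share at least $d=q^3$ elements with probability at most $\binom{\sqrt n}{d}n^{-d/2}\leq 1/d!$. Since $\#(J)^2=e^{O(d)}$, the probability that (i) fails tends to $0$ as $q\to\infty$.

Now fix an $(n/q)$-set $Y$. By Claim~1 and \eqref{eq:beat}, there are $2n$ types which are not skew for $Y$ and which beat every type skew for $Y$. Let $z$ be one of them. Each cell of $\pi_z$ contains at least $n/(2q^3)=128q^{11}\geq 16q^7+q^5$ elements of $Y$. Hence $Y$ contains a tail of type $z$, whatever $D_z$ may be.

We show that $Y$ contains a head of type $z$ with probability at least $1/2$. The mean of $\#(D_z\cap Y)$ is $2h$. By \eqref{eq:chernoff}, we have $\#(D_z\cap Y)\geq h$ except with probability at most $e^{-h/4}$. Conditionally on this event, pick a uniformly random $h$-subset $H$ of $D_z\cap Y$. By symmetry, $H$ is uniformly distributed among the $h$-subsets of $Y$. If $y$ beats $z$, then $y$ is not skew for $Y$. So the number of elements of $H$ in a given cell of $\pi_y$ is hypergeometric with mean at least $h/(2q^2)=4q^4$. By \eqref{eq:chernoff} again, the probability that $Y$ contains no head of type $z$ is at most
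\[
e^{-h/4}+\#(J)\,q^2e^{-q^4/2}\leq\frac12 .
\]

The partitions being fixed, the heads of type $z$ depend on $D_z$ alone. So these events are independent for our $2n$ types, and (ii) fails for $Y$ with probability at most $4^{-n}$. Summing over $Y$, we see that (ii) fails with probability at most $2^{-n}$.
\end{claimproof}

Fix such sets, and let $Z\subseteq U$ be as in (b). Then $Z$ does not contain a head and a tail of the same type, so $\#(Z)<n/q$ by (ii). Let $J_0$ be the set of types having a head contained in $Z$.

\claim{3} $\#(J_0)\leq 2q$.

\begin{claimproof}
Otherwise the average out-degree of the tournament induced on $J_0$ is at least $q$. So some $y\in J_0$ beats $q$ distinct types $z_1,\dots,z_q\in J_0$. For each $i$ take a head $H_i\subseteq Z$ of type $z_i$. Let $S$ be any cell of $\pi_y$. By the definition of a head, $H_i\subseteq D_{z_i}$ and $\#(H_i\cap S)\geq 2q^4$. By (i), at most $q\cdot q^3$ elements of $H_i$ lie in one of the $q$ sets $D_y$ and $D_{z_j}$ $(j\neq i)$. Discarding these leaves $q$ pairwise disjoint subsets of $(Z\cap S)\smallsetminus D_y$, each of size at least $q^4$. Hence
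\[
\#\bigl((Z\cap S)\smallsetminus D_y\bigr)\geq q^5
\]
for every cell $S$ of $\pi_y$. Thus $Z$ contains a tail of type $y$. It also contains a head of type $y$, a contradiction.
\end{claimproof}

Let $z\in J_0$. Since $U$ contains no tail of type $z$, some cell $S_z$ of $\pi_z$ has fewer than $q^5$ elements in $U\smallsetminus D_z$. Therefore every tail of type $z$ meets $S_z\smallsetminus U$. Put
\[
W=\bigcup_{z\in J_0}(S_z\smallsetminus U).
\]
By Claim~3, $\#(W)\leq 2q\cdot n/q^2=2n/q$. This proves (b).
\end{proof}

From now on $\ell$ is a sufficiently large integer, and we apply Theorem~\ref{thm:skeleton} with $q=\ell^2$. Thus $n=256\ell^{28}$, $h=8\ell^{12}$ and $w=\ell^{14}$. We put
\[
\eta=\frac{\log\ell}{\ell},\qquad b_0=(\ell+16)w,\qquad t_0=(\ell+4)n.
\]

\begin{construction}\label{con:near}
For each $v\in V$ take a copy $\cE_v$ of the family $\cE(\ell)$ of Theorem~\ref{thm:gadget}. Let the point sets $P_v$ of these copies be pairwise disjoint, and let $P$ be their union, so that $\#(P)=2\ell^3n$. Let $\cB$ consist of all sets
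\begin{equation}\label{eq:block}
\bigcup_{v\in H}A_v\ \cup\ \bigcup_{v\in T}E_v ,
\end{equation}
where $H$ is a head, $T$ is a tail of the same type, $A_v\in\cE_v^\top$ for $v\in H$, and $E_v\in\cE_v$ for $v\in T$.
\end{construction}

\begin{theorem}\label{thm:near}
The family $\cB$ is $b_0$-uniform and $\#(\cB)\leq 2^{(1+O(\eta))b_0}$. Every blocking set $X$ of $\cB$ has the following two properties.
\begin{enumerate}[\upshape(a)]
\item $X$ contains a block of $\cE_v$ for at least $n-n/\ell^2$ elements $v\in V$.
\item $X$ contains a blocking set of $\cB$ with at most $t_0$ points.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $2\ell^2h=16w$. As $H$ and $T$ are disjoint, the set \eqref{eq:block} has $2\ell^2h+\ell w=b_0$ points. It is determined by $H$, $T$ and the sets $A_v$ and $E_v$. So Theorem~\ref{thm:gadget} gives
\[
\#(\cB)\leq n^{h+w}\,\ell^{16w}\,(5\ell^22^\ell)^w=2^{\ell w}\ell^{O(w)}\leq 2^{(1+O(\eta))b_0}.
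\]

Let $X$ be a blocking set of $\cB$, and put
\begin{align*}
Z&=\{v\in V: X\text{ contains no block of }\cE_v\},\\
U&=\{v\in V: X\text{ is not a blocking set of }\cE_v\}.
\end{align*}
Since $\cE_v$ is not $2$-colourable, \eqref{eq:colour} shows that $Z\subseteq U$. If $v\in U$, then some block of $\cE_v$ avoids $X$. If $v\in Z$, then $P_v\smallsetminus X$ is a blocking set of the unmixed family $\cE_v$, so some transversal of $\cE_v$ avoids $X$. Consequently a head in $Z$ and a tail of the same type in $U$ would produce a block \eqref{eq:block} disjoint from $X$, which is impossible. So Theorem~\ref{thm:skeleton}(b) applies. It gives $\#(Z)<n/\ell^2$, which is (a), and it provides a set $W\subseteq V\smallsetminus U$.

For each $v\in V\smallsetminus Z$, select a block of $\cE_v$ contained in $X$. For each $v\in W$, select also a transversal of $\cE_v$ contained in $X$; this is possible because $v\notin U$. Let $X'\subseteq X$ be the union of all the selected sets. Then
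\[
\#(X')\leq \ell n+\frac{2n}{\ell^2}\cdot2\ell^2=t_0 .
\]
Consider a block \eqref{eq:block}. If there is an element $v\in H\smallsetminus Z$, then $A_v$ meets the selected block of $\cE_v$. If instead $H\subseteq Z$, then there is an element $v\in T\cap W$, and $E_v$ meets the selected transversal of $\cE_v$. So $X'$ is a blocking set of $\cB$, which proves (b).
\end{proof}

Next we make all minimal blocking sets equal in size. Put
\[
r=\frac{2\ell^2n}{w}=512\ell^{16},\qquad b=rb_0=2\ell^2(\ell+16)n .
\]
Note that $b\geq\#(P)$, and that $t_0$ and $b$ have order $\ell^{29}$ and $\ell^{31}$ respectively.

\begin{construction}\label{con:exact}
Add new points to $P$ to obtain a set $Q$ with $\#(Q)=t_0+b-1$. Let $t$ be an integer with $\ell^{63}\leq t\leq\ell^{65}$, and write
\[
t=Mt_0+2b^2+\rho,\qquad 0\leq\rho<t_0,
\]
with $M$ and $\rho$ integers. As $\ell$ is large, $r\leq M\leq\ell^{65}$. Take $M$ pairwise disjoint copies $(Q_i,\cB_i)$ of the pair $(Q,\cB)$. The family $\cG_t$ has the following blocks:
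\begin{enumerate}[(1)]
\item all $b$-subsets of $Q_i$, for $1\leq i\leq M$;
\item all unions of $r$ blocks taken from $r$ different families $\cB_i$;
\item the blocks of a copy of $\cE(b)$ on new points;
\item $\rho$ pairwise disjoint $b$-sets of further new points.
\end{enumerate}
\end{construction}

\begin{theorem}\label{thm:exact}
For $\ell^{63}\leq t\leq\ell^{65}$, the family $\cG_t$ is $b$-uniform, unmixed and not $2$-colourable, and
\[
\tr{\cG_t}=t,\qquad \#(\cG_t)\leq 2^{(1+O(\eta))b},\qquad \#(\cG_t^\top)\leq 2^{(1+O(\eta))t}.
\]
\end{theorem}
\begin{proof}
The family is $b$-uniform because $b=rb_0$. It is not $2$-colourable because it contains $\cE(b)$. Since $\binom{\#(Q)}{b}=\binom{\#(Q)}{t_0-1}$, counting the four kinds of blocks gives
\[
\#(\cG_t)\leq M\,\#(Q)^{t_0}+\bigl(M\,\#(\cB)\bigr)^r+5b^22^b+\rho .
\]
The numbers $M$, $\#(Q)$, $b$ and $\rho$ are at most $\ell^{O(1)}$, while $t_0\leq b/\ell$ and $r\leq b/\ell$. So, by Theorem~\ref{thm:near}, the right-hand side is at most $2^{(1+O(\eta))b}$.

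A set $X$ meets all blocks of kind (1) if and only if $\#(X\cap Q_i)\geq t_0$ for every $i$. It meets all blocks of kind (2) if and only if it is a blocking set of all but at most $r-1$ of the families $\cB_i$.

Let $X$ be a minimal blocking set of $\cG_t$, and suppose that $\#(X\cap Q_i)>t_0$ for some $i$. If $X$ is not a blocking set of $\cB_i$, delete any point of $X\cap Q_i$. If it is, then by Theorem~\ref{thm:near}(b) we can delete a point of $X\cap Q_i$ so that it remains one. In either case both conditions of the preceding paragraph still hold, contrary to minimality. So $X$ has exactly $t_0$ points in each $Q_i$. The blocks of kinds (3) and (4) lie on separate point sets, in which $X$ has exactly $2b^2$ and $\rho$ points respectively. Therefore $\#(X)=t$. Thus $\cG_t$ is unmixed and $\tr{\cG_t}=t$.

It remains to count the transversals. Let $\cA$ be the family of those $t_0$-subsets of $Q$ which are blocking sets of $\cB$. It is non-empty by Theorem~\ref{thm:near}(b). By Theorem~\ref{thm:near}(a), each member of $\cA$ consists of one block from each of $n-n/\ell^2$ of the families $\cE_v$, together with
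\[
t_0-\ell(n-n/\ell^2)=4n+n/\ell\leq 5n
\]
further points of $Q$. Hence
\[
\#(\cA)\leq 2^n\,(5\ell^22^\ell)^n\,\#(Q)^{5n}=2^{\ell n}\ell^{O(n)}\leq 2^{(1+O(\eta))t_0}.
\]
A transversal of $\cG_t$ meets $Q_i$ in a copy of a member of $\cA$, apart from fewer than $r$ exceptional indices $i$. There are at most $2^M$ choices for the set of exceptional indices, and at most $\#(Q)^{t_0}$ choices for the intersection with each exceptional $Q_i$. Using Theorem~\ref{thm:gadget} for the blocks of kind (3), we get
\[
\#(\cG_t^\top)\leq \#(\cA)^M\cdot 2^M\,\#(Q)^{rt_0}\,b^{2b^2+\rho}.
\]
Here $\#(\cA)^M\leq2^{(1+O(\eta))t}$, since $Mt_0\leq t$. Also $M\leq t/\ell$, $rt_0=O(\ell^{45})$ and $2b^2+\rho=O(\ell^{62})$. As $t\geq\ell^{63}$, the logarithm of the product of the other three factors is $O(t/\ell+\ell^{62}\log\ell)=O(\eta t)$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $k\geq2$,
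\[
2^{k-1}\leq\mu(k)\leq 2^{\,k+Ck^{63/64}\log k}.
\]
In particular, $\mu(k)\leq 2^{k+k^{0.99}}$ for all large $k$, and $\mu(k)^{1/k}\to2$.
\end{theorem}
\begin{proof}
The lower bound is that of Erd\H{o}s \cite{E63}: a random $2$-colouring makes each block monochromatic with probability $2^{1-k}$.

The $j$-subsets of a $(2j-1)$-set form a $3$-chromatic $j$-clique, so $\mu(j)\leq4^j$ for all $j\geq2$. It therefore suffices to prove the upper bound for large $k$. Put $\ell=\lfloor k^{1/64}\rfloor$, so that $\ell^{64}\leq k\leq\ell^{65}$. By Theorem~\ref{thm:exact}, there is a number $\gamma\geq1$ with $\gamma=1+O(\eta)$ such that
\[
\#(\cG_t)\leq2^{\gamma b}\quad\text{and}\quad\#(\cG_t^\top)\leq2^{\gamma t}\qquad\text{for }\ \ell^{63}\leq t\leq k .
\]
Apply Theorem~\ref{thm:step} to $\cG_t$ and divide by $2^{\gamma t}$. This gives
\begin{equation}\label{eq:recursion}
\frac{\mu(t)}{2^{\gamma t}}\leq 1+\frac{\mu(t-b)}{2^{\gamma(t-b)}}\qquad\text{for }\ \ell^{63}\leq t\leq k .
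\end{equation}
Use \eqref{eq:recursion} for $t=k,\,k-b,\,k-2b,\dots$, stopping when the argument on the right first drops below $\ell^{63}$. Call its final value $k_0$. Then $2\leq\ell^{63}-b\leq k_0<\ell^{63}\leq k/\ell$, and we obtain
\[
\mu(k)\leq 2^{\gamma k}\bigl(k+\mu(k_0)\bigr)\leq 2^{\gamma k}\bigl(k+4^{k/\ell}\bigr)=2^{k+O(\eta k)} .
\]
Since $\eta k=O(k^{63/64}\log k)$, the theorem follows.
\end{proof}

\end{document}
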